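\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\renewcommand{\k}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\renewcommand{\a}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\Db}{\mathcal Db}
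\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Integrable matrix coefficients]{Integrable Matrix Coefficients Determine Branching Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a reductive subgroup of a real reductive group $G$, and let $M$ be a Harish-Chandra module of $G$ whose matrix coefficients are integrable on $H$. We prove that the higher relative Lie algebra homology of $M$ with respect to $H$ vanishes, and that integration over $H$ pairs the coinvariants of $M$ and of its contragredient nondegenerately. The subgroup need not be spherical, and no unitarity or positivity is assumed. As applications, the multiplicity of a discrete series of $H$ in a tempered representation of $G$ equals the corresponding algebraic multiplicity, and the higher Ext groups vanish for tempered Gan--Gross--Prasad pairs. Moreover, throughout the range of absolute convergence, the theta integral detects occurrence in Howe's correspondence, and the full theta lift is zero or irreducible.
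\end{abstract}

\maketitle

\section{Introduction and notations}

\subsection{Reductive pairs}
By a reductive group we mean a Lie group $G$ with a homomorphism, with finite kernel, onto an open subgroup of the real points of a reductive algebraic group $G_\C$ defined over $\R$. The group $G_\C$ may be disconnected. A reductive subgroup is a closed subgroup $H$ whose image is open in the real points of a reductive subgroup $H_\C\subset G_\C$ defined over $\R$. We fix such a pair, and a Cartan involution $\theta$ of $G$ which preserves $H$.

\subsection{Conventions}
Real Lie algebras carry a subscript $0$, which is dropped for their complexifications. A Harish-Chandra module is a finitely generated admissible $(\g,K)$ module. It has finite length. A pairing of two vector spaces, possibly of infinite dimension, is called nondegenerate if both its kernels are zero. Sesquilinear pairings are linear in the first variable.

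\subsection{Notations}
Let $K\subset G$ and $K_H\subset H$ be the fixed groups of $\theta$, and write $\g=\k+\p$ and $\h=\k_H+\p_H$. Put $d=\dim\p_H$. Let $M$ be a Harish-Chandra module of $G$, with contragredient $M^c$. For $u\in M^c$ and $v\in M$, the matrix coefficient $g\mapsto u(gv)$ is denoted by $c_M(u\otimes v)$. We abbreviate
\[
  \oH_i(M)=\oH_i(\h,K_H;M).
\]
Thus $\oH_0(M)$ is the space of coinvariants, and its dual is $\Hom_{\h,K_H}(M,\C)$.

\subsection{Integrals of matrix coefficients}
We say that $M$ is $\oL^1$ on $H$ if $c_M(u\otimes v)|_H$ is integrable for all $u\in M^c$ and $v\in M$. In this case
\[
  I(u,v)=\int_H c_M(u\otimes v)(h)\,dh
\]
is invariant under $(\h,K_H)$ in each variable. Every $u$ therefore gives an invariant functional on $M$. This is a basic construction in branching problems and in theta correspondence. Its difficulty is that the integral might vanish although invariant functionals exist.

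Jian-Shu Li proved nonvanishing for theta lifts in the stable range \cite{Li1}, and for certain lifts of discrete series by showing that the integrand is positive \cite{Li2}. Sun \cite{Su1} named this property Li positivity and established it for a large class of $K$ types by means of Eisenstein integrals. Under an $\oL^1$ hypothesis he deduced a lower bound for branching multiplicities \cite[Section 7.8]{Su1}. Such an argument sees only the functionals which are nonzero on a chosen $K$ type. Our main result is that the integral sees all of them.

\begin{theorem}\label{T:main}
Assume that $M$ is $\oL^1$ on $H$. Then
\begin{enumerate}
  \item $\oH_i(M)=0$ for all $i>0$;
  \item the pairing $I:\oH_0(M^c)\times\oH_0(M)\rightarrow\C$ is nondegenerate.
\end{enumerate}
\end{theorem}

The space $\oH_0(M)$ can be infinite dimensional. The hypothesis cannot be weakened to $\oL^{1+\epsilon}$, see Section \ref{S:sl2}. In Section \ref{S:branching} we apply the theorem to the discrete spectrum of restrictions, to Gan--Gross--Prasad pairs and to theta lifts.

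The closest earlier results known to us concern special pairs. For tempered representations, the nonvanishing of the integral in the presence of a continuous invariant functional was proved by Sakellaridis and Venkatesh for strongly tempered $p$-adic spherical varieties \cite[Section 6.4]{SaV}, and by Beuzart-Plessis for real unitary Gan--Gross--Prasad pairs \cite{BP}. The vanishing of higher Ext groups for Gan--Gross--Prasad pairs was proposed by Prasad \cite{Pr}. See \cite{CS,Ch} for $p$-adic groups, and \cite{WZ} for smooth representations of archimedean general linear groups. Loke and Ma \cite{LM} proved the irreducibility of full theta lifts of unitary representations in the stable range, and Chen and Zou \cite{CZ} studied the $p$-adic question for generic parameters.

The proof starts, as \cite{Su1} does, from Flensted-Jensen's duality \cite{FJ}. This replaces the integral over $H$ by an integral over a complex affine symmetric space $X$. The groups $\oH_i(M)$ form the invariant part of a de Rham cohomology of $X$. We show that integrability forces the invariant forms to lift to compactly supported cohomology. Part (1) then follows because $X$ is affine, and part (2) follows from Poincar\'e duality.

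Several ingredients come from elsewhere. The duality we use is Kashiwara's \cite{Ka}. Integrating a sesquilinear pairing over the flag variety is an idea of Schmid and Vilonen \cite{SV}, developed in \cite{DV}, where pairings are also extended by analytic continuation. The relation between Jacquet modules and the behavior of $\DD$-modules at infinity appears in \cite{ENV,BG}.

\section{Flensted-Jensen's duality for $\DD$-modules}\label{S:duality}

In this section and the next we make the following assumptions.
\begin{equation}\label{E:standing}
\begin{gathered}
  \textrm{$G$, $H$, $G_\C$ and $H_\C$ are connected, $M$ is irreducible,}\\
  \textrm{and the kernel of $H\rightarrow H_\C$ acts trivially on $M$.}
\end{gathered}
\end{equation}
Let $U\subset G_\C$ be the compact form with Lie algebra $\k_0+i\p_0$, and put $U_H=U\cap H_\C$.

\subsection{Localization}
Let $\BB=G_\C/B$ be the flag variety, with $B=TN_B$. The roots of $N_B$ are declared negative, so that dominant weights give globally generated line bundles. For $\lambda\in\operatorname{Lie}(T)^*$ let $\DD_\lambda$ be the sheaf of twisted differential operators with infinitesimal character $\lambda$. Thus $\DD_{\mu+\rho}$ acts on $\OO(\mu)$. Real parts and conjugates of weights refer to the real span of the characters of $T$. We always take $\re\lambda$ dominant.

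We use the following results of \cite{BB}. Quasi-coherent $\DD_\lambda$-modules have no higher cohomology. If $\LL$ is a simple $\DD_\lambda$-module, then $\Gamma(\LL)$ is zero or an irreducible $\g$ module. In the second case, which always holds when $\re\lambda$ is regular, $\Gamma(\LL)$ generates $\LL$ over $\OO$. Finally $M=\Gamma(\MM)$ for some $\lambda$ and some simple $K_\C$ equivariant $\DD_\lambda$-module $\MM$, which is regular holonomic.

\subsection{Hermitian duals}
Let $\Db_\lambda$ be the sheaf on $\BB$ of distributions $F$ on $G_\C$ such that
\[
  F(gtn)=|t|^{2(\rho-\lambda)}F(g),\qquad t\in T,\ n\in N_B.
\]
We use the same symbol for the analogous sheaf on $Y\times\BB$, where $Y$ is a smooth variety. We need two theorems on regular holonomic modules. They are stated without a twist in \cite{Ka}, \cite[Chapter VII]{Bj} and \cite[Chapter 12]{Mo}, and the twist is locally trivial on $\BB$.

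\smallskip
(D1) Each regular holonomic $\DD_Y\boxtimes\DD_\lambda$-module $\NN$ has a Hermitian dual $\NN^\dagger$. This is a regular holonomic $\DD_Y\boxtimes\DD_{\bar\lambda}$-module with a pairing
\[
  S:\NN\times\NN^\dagger\rightarrow\Db_\lambda,\qquad S(Pm,Qm')=P\bar Q\,S(m,m').
\]
The analytic local sections of $\NN$ are exactly the maps $m'\mapsto S(\cdot,m')$ from $\NN^\dagger$ to $\Db_\lambda$ which satisfy this rule for the operators $Q$. The functor $\dagger$ is exact, contravariant and involutive. It commutes with smooth pull back and with tensoring by $\OO(\mu)$.

\smallskip
(D2) Let $Y$ be projective of dimension $d$, and let $p:Y\times\BB\rightarrow\BB$ be the projection. Put $p_+\NN=Rp_*(\Omega_Y^\bullet\otimes\NN)[d]$. Then
\[
  (\HH^ip_+\NN)^\dagger=\HH^{-i}p_+(\NN^\dagger).
\]
For $i=0$, the classes of two forms $\eta,\eta'$ of top degree pair to $\int_YS(\eta,\eta')$, up to a nonzero constant.

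\smallskip
The algebraic structure on $\NN^\dagger$ comes from the Riemann--Hilbert correspondence. On projective varieties, algebraic and analytic global sections of these modules agree.

\subsection{A pairing of global sections}
Let $\NN$ be a regular holonomic $\DD_\lambda$-module. For $v\in\Gamma(\NN)$, $v'\in\Gamma(\NN^\dagger)$ and $g\in G_\C$, put
\[
  \Psi(g;v,v')=\int_U S(v,v')(g^{-1}u)\,du,\qquad \la v,v'\ra=\Psi(1;v,v').
\]
Then $\Psi$ is the Poisson transform of $S(v,v')$. It is real analytic and left $U$ invariant. Its derivatives at $1$ are linear combinations of the numbers $\la Pv,Qv'\ra$ with $P,Q\in\U(\g)$. The pairing $\la\,,\,\ra$ is invariant under the Lie algebra of $U$.

\begin{lemma}\label{L:pairing}
The pairing $\Gamma(\NN)\times\Gamma(\NN^\dagger)\rightarrow\C$ is nondegenerate.
\end{lemma}

\begin{proof}
First let $\NN=\LL$ be simple, with $\Gamma(\LL)$ and $\Gamma(\LL^\dagger)$ both nonzero. These spaces generate $\LL$ and $\LL^\dagger$, so some $S(v,v')$ is nonzero. The Poisson transform is injective when $\re\lambda$ is dominant \cite{He}. Hence $\Psi(\cdot\,;v,v')$ has a nonzero derivative at $1$, and the pairing is nonzero. It is nondegenerate by irreducibility.

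Next we show that $\Gamma(\LL)\neq0$ implies $\Gamma(\LL^\dagger)\neq0$. Let $F$ be the irreducible representation of $G_\C$ with a regular highest weight $\mu$. The sheaf $\LL\otimes\OO(\mu)\otimes F^*$ is filtered with quotients $\LL\otimes\OO(\nu)$, where $\nu$ is a sum of positive roots and $\nu=0$ occurs once. As $\re\lambda$ is dominant, $\lambda+\nu$ is conjugate to $\lambda$ only for $\nu=0$. So $\Gamma(\LL)$ is the $\lambda$ primary component of $\Gamma(\LL\otimes\OO(\mu))\otimes F^*$. The same holds for $\LL^\dagger$ and $\bar\lambda$. By the first paragraph, applied to $\lambda+\mu$, these two tensor products have a nondegenerate invariant pairing. It pairs the two primary components nondegenerately, which gives the claim.

In general let $0\neq v\in\Gamma(\NN)$, and let $\LL$ be a simple quotient of $\NN_1=\DD_\lambda v$. The image of $v$ in $\Gamma(\LL)$ is nonzero, so it pairs nontrivially with an element of $\Gamma(\LL^\dagger)\subset\Gamma(\NN_1^\dagger)$. This element lifts to $\Gamma(\NN^\dagger)$, since $\Gamma$ is exact. The other kernel is treated in the same way.
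\end{proof}

Put $M^\dagger=\Gamma(\MM^\dagger)$. This is a $(\g,K)$ module, and the pairing is $K$ invariant. By the lemma, $v'\mapsto\la\cdot\,,v'\ra$ is a conjugate linear bijection from $M^\dagger$ to $M^c$. We write $v'$ also for its image. For $Y\in\p_0$ we have $\la Yv,v'\ra=\la v,Yv'\ra$, and therefore
\begin{equation}\label{E:FJ}
  \Psi(\exp Y;v,v')=c_M(v'\otimes v)(\exp 2Y).
\end{equation}
Indeed, both sides are analytic in $Y$, and along the line $\R Y$ both have $n$-th derivative $2^n\la Y^nv,v'\ra$ at the origin.

\subsection{Invariant forms}
Let $K_{H,\C}\subset H_\C$ be the connected subgroup with Lie algebra $\k_H$. Put
\[
  X=H_\C/K_{H,\C}.
\]
This is a smooth affine variety of dimension $d$, with base point $o$. The pull back of $\MM$ under $(h,b)\mapsto h^{-1}b$ descends from $H_\C\times\BB$ to $X\times\BB$. We get an $H_\C$ equivariant regular holonomic module $\widetilde\MM$. Its sections along $\BB$ form the bundle $H_\C\times_{K_{H,\C}}M$ over $X$.

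If $h=h(x)$ is a local lift of $x\in X$ to $H_\C$ and $v\in M$, the translate $h\cdot v$ is a local section of this bundle. The action of $Y\in\g$ along $\BB$ and the connection along $X$ are given by
\begin{equation}\label{E:rules}
  h\cdot(Yv)=(\Ad_hY)(h\cdot v),\qquad \nabla(h\cdot v)=h\cdot\big((h^{-1}dh)v\big).
\end{equation}
The same construction applied to $\MM^\dagger$ gives $\widetilde\MM^\dagger$, and $S(h\cdot v,h\cdot v')$ is the translate of $S(v,v')$ by $h$.

Since $X$ is affine and $\Gamma$ is exact, the hypercohomology of $\Omega_X^\bullet\otimes\widetilde\MM$ is computed by the complex of global sections
\[
  \mathcal A^\bullet=\Gamma(X\times\BB,\Omega^\bullet_X\otimes\widetilde\MM).
\]
The group $H_\C$ acts algebraically on $\mathcal A^\bullet$, so the invariants form a direct summand. By \eqref{E:rules}, this summand is the relative Lie algebra complex
\[
  C^\bullet=\Hom_{K_H}(\wedge^\bullet(\h/\k_H),M).
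\]
Here $c\in C^k$ corresponds to the form
\begin{equation}\label{E:omega}
  \omega_c=h\cdot c(h^{-1}dh,\dots,h^{-1}dh).
\end{equation}
Poincar\'e duality \cite[Chapter III]{KV} identifies $\oH^k(C^\bullet)$ with $\oH_{d-k}(M)$. In particular $C^d=M^{K_H}$, and we write $\omega_v$ for the form attached to $v\in M^{K_H}$. The same applies to $M^\dagger$.

Pairing two forms $\eta,\eta'$ of top degree along $\BB$ gives a smooth $(d,d)$-form $\la\eta,\eta'\ra$ on $X$. To a $U_H$ invariant function $\phi$ on $X$ we attach the $K_H$ bi-invariant function on $H$ given by
\[
  \phi^\flat(k\exp2Y)=\phi(\exp(Y)o),\qquad k\in K_H,\ Y\in\p_{H,0}.
\]

\begin{lemma}\label{L:integral}
There is a constant $C\neq0$ such that
\[
  \int_X\phi\,\la\omega_v,\omega_{v'}\ra=C\int_H\phi^\flat(h)\,c_M(v'\otimes v)(h)\,dh
\]
for all $K_H$ fixed $v\in M$ and $v'\in M^\dagger$, whenever either side converges absolutely.
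\end{lemma}

\begin{proof}
The form $\la\omega_v,\omega_{v'}\ra$ is the invariant measure of $X$ times the $U_H$ invariant function $ho\mapsto\Psi(h;v,v')$. The map $(u,Y)\mapsto u\exp(Y)o$ identifies $U_H\times_{K_H}\p_{H,0}$ with $X$. Its Jacobian is the determinant on $\p_{H,0}$ of
\[
  \cosh(\ad Y)\,\frac{\sinh(\ad Y)}{\ad Y}=\frac{\sinh(2\ad Y)}{2\ad Y}.
\]
Up to a constant, this is also the Jacobian of $Y\mapsto\exp(2Y)K_H$. Now apply \eqref{E:FJ}.
\end{proof}

\section{Invariant forms at infinity}

\subsection{Exponents}
Let $\a_0\subset\p_{H,0}$ be a maximal abelian subspace, and let $A\subset H_\C$ be the torus with Lie algebra $\a$. Choose positive restricted roots of $\a_0$ in $\h$. Let $N\subset H_\C$ be the corresponding unipotent group, and let $2\rho_H$ be their sum, with multiplicities.

For $\xi\in\a_0$, let $\n_\xi\subset\g$ be the sum of the eigenspaces of $\ad\xi$ with positive eigenvalues. The quotient $M/\n_\xi M$ is a Harish-Chandra module of the centralizer $L_\xi$ of $\xi$ in $G$ \cite[Chapter 4]{Wa}. Hence $\xi$ satisfies a polynomial equation on it. We call its eigenvalues there the \emph{exponents of $M$ along $\xi$}.

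\begin{definition}
The module $M$ is \emph{nonresonant} if, for every nonzero dominant cocharacter $\xi$ of $A$, no exponent along $\xi$ is an integer less than or equal to $2\rho_H(\xi)$.
\end{definition}

\begin{lemma}\label{L:exponents}
Assume that $M$ is $\oL^1$ on $H$. If $\xi\in\a_0$ is dominant and nonzero, then every exponent $\chi$ along $\xi$ satisfies $\re\chi>2\rho_H(\xi)$. In particular $M$ is nonresonant.
\end{lemma}

\begin{proof}
Put $a_r=\exp(-r\xi)$. We first show that
\begin{equation}\label{E:decay}
  c_M(u\otimes v)(a_r)=o(e^{-2r\rho_H(\xi)}),\qquad r\rightarrow+\infty.
\end{equation}
Let $\Phi(h)$ be the norm of the matrix of coefficients on two finite dimensional $K$ stable subspaces containing $u$ and $v$. It is $K_H$ bi-invariant. Fix a compact $K_H$ bi-invariant neighborhood $\Omega$ of $1$ in $H$. Derivatives of matrix coefficients are matrix coefficients. So Sobolev's inequality gives an integrable function $\Phi_1$ with $\Phi(h)\leq\int_{h\Omega}\Phi_1$ for all $h\in H$.

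Take a maximal family of disjoint sets $k_ja_r\Omega$ with $k_j\in K_H$. The sets $k_ja_r\Omega\Omega^{-1}\Omega$ cover $K_Ha_r\Omega$, whose volume is at least a constant times $e^{2r\rho_H(\xi)}$. So the family has at least $C_1e^{2r\rho_H(\xi)}$ members, with $C_1>0$. Summing over the family gives
\[
  C_1e^{2r\rho_H(\xi)}\Phi(a_r)\leq\int_{K_Ha_r\Omega}\Phi_1.
\]
The right side tends to zero, which proves \eqref{E:decay}.

Choose a minimal parabolic subgroup of $G$, with split part $\a_G\supset\a$ and nilradical $\n_G$, for which $\xi$ is dominant. Casselman's subrepresentation theorem for $L_\xi$ shows that $\chi=\mu(\xi)$ for a weight $\mu$ of $\a_G$ on $M/\n_GM$. The minimal such weights are the leading exponents of the matrix coefficients of $M$ in the negative chamber \cite[Theorem II.2.1]{Mi}. Hence some leading exponent $\mu'$ satisfies $\re\mu'(\xi)\leq\re\chi$.

We now use the asymptotic expansion along a wall \cite{CM}, \cite[Section 4.4]{Wa}:
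\[
  c_M(u\otimes v)(a_rl)\sim\sum_\zeta e^{-r\zeta}P_\zeta(r,l),\qquad l\in L_\xi.
\]
Here $P_\zeta$ is polynomial in $r$ and analytic in $l$, and the expansion may be differentiated in $l$. For suitable $u$ and $v$, the term $\zeta=\mu'(\xi)$ is not identically zero on the identity component of $L_\xi$. After applying an element of $\U(\operatorname{Lie}L_\xi)$ to $v$, we may assume that $P_\zeta(\cdot\,,1)\neq0$. Then \eqref{E:decay} forces $\re\mu'(\xi)>2\rho_H(\xi)$.
\end{proof}

\subsection{A compactification}\label{S:compact}
Let $A_X=A/(A\cap K_{H,\C})$. Since $A\cap K_{H,\C}$ has exponent at most two, twice a cocharacter of $A_X$ is a cocharacter of $A$.

We recall the toroidal embeddings of $X$ from \cite{DP} and \cite[Sections 26 and 29]{Ti}. The smooth projective ones correspond to regular projective subdivisions of the dominant chamber of $\a_0$, for the cocharacter lattice of $A_X$. In such an embedding $\overline X$, the boundary $D$ is a divisor with normal crossings. Each maximal cone gives a toric chart $A_X\subset\C^\ell$, where $\ell=\dim A$. The map $(n,a)\mapsto nao$ extends to an open embedding of $N\times\C^\ell$ in $\overline X$. In this chart $D$ is given by $t_1\cdots t_\ell=0$. The $H_\C$ translates of these charts cover $\overline X$.

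We choose a subdivision such that no weight of $\a_0$ in $\g$ changes sign on a cone. Give $\OO(D)$ a $U_H$ invariant Hermitian metric, and let $\varrho$ be the squared norm of its canonical section. We scale the metric so that $\varrho\leq1$. Let $j:X\times\BB\rightarrow\overline X\times\BB$ be the inclusion.

\subsection{Regularization}
The next proposition is the main step. Its point is that the poles of $m'$ along $D$ are unrestricted. They affect only the antiholomorphic exponents of the integrand, and a pole at $s=0$ is already excluded by the holomorphic ones.

\begin{proposition}\label{P:regular}
Assume that $M$ is nonresonant. Let $c\in C^k$, and let $f$ be a local equation of $D$. Let $\omega$ be either $\omega_c$ or $(df/f)\wedge\omega_c$. For every local section $m'$ of $j_*\widetilde\MM^\dagger$, the current
\[
  \varrho^s\,S(\omega,m')
\]
on $\overline X\times\BB$, defined for $\re s\gg0$, continues meromorphically to $\re s>-1$ and is holomorphic at $s=0$.
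\end{proposition}

\begin{proof}
The assertion is local, and it is unchanged if $\varrho$ is multiplied by a smooth positive function. As $\omega_c$ is $H_\C$ invariant, we may work in a chart $N\times\C^\ell$ and take $\varrho=|t_1\cdots t_\ell|^2$. We pull everything back to the finite cover $t_i=z_i^2$. This is harmless, because test forms pull back to test forms.

Let $\xi_1,\dots,\xi_\ell$ be twice the generators of the cone. They are dominant cocharacters of $A$. On the cover we have the lift
\[
  h=n\,z_1^{\xi_1}\cdots z_\ell^{\xi_\ell}\in H_\C.
\]
For a weight $\beta$ of $\a$, put $\underline\beta=(\beta(\xi_1),\dots,\beta(\xi_\ell))$. Let $Y_j$ be a basis of $\operatorname{Lie}N$ with weights $\beta_j$, and let $\eta_j$ be the dual left invariant forms on $N$. Then
\[
  h^{-1}dh=\sum_j z^{-\underline\beta_j}\,\eta_j\,Y_j+\sum_i\frac{dz_i}{z_i}\,\xi_i.
\]
Each $\eta_j$ and each $dz_i/z_i$ occurs at most once in a nonzero wedge product. By \eqref{E:omega}, $\omega$ is therefore a sum of holomorphic forms multiplied by sections $z^e(h\cdot v)$, with $v\in M$, $e\in\mathbb Z^\ell$ and
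\begin{equation}\label{E:range}
  e_i\geq-2\rho_H(\xi_i)-1,\qquad i=1,\dots,\ell.
\end{equation}
So it is enough to prove the assertion for
\[
  Z(e,v)=|z_1\cdots z_\ell|^{4s}\,z^e\,S(h\cdot v,m'),
\]
where $e$ satisfies \eqref{E:range}. We fix $m'$ and a small relatively compact open set.

The section $m'$ is a combination of sections $h\cdot v'$, with coefficients which are meromorphic along $z_1\cdots z_\ell=0$. The distribution $S(h\cdot v,h\cdot v')$ is a translate of a fixed distribution on the compact manifold $\BB$. Hence $S(h\cdot v,m')$ is a smooth function of $(n,z)$ off the boundary, with values in distributions of a fixed order. It and its derivatives grow at most like powers of $|z_1\cdots z_\ell|^{-1}$. Thus $Z(e,v)$ is defined for $\re s\gg0$, and we may differentiate it there.

By the choice of the subdivision, there is a minimal parabolic subgroup of $G$ with $\a_G\supset\a$ for which all the $\xi_i$ are dominant. Let $Y$ be a root vector in its nilradical $\n_G$, with weight $\beta$. Then $\underline\beta\geq0$. The two rules \eqref{E:rules} give
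\begin{align}
  Z(e,Yv)&=(\Ad_nY)\,Z(e+\underline\beta,v),\label{E:one}\\
  Z\big(e,(\xi_i+y_i)v\big)&=\partial_{z_i}Z(e+\epsilon_i,v),\qquad y_i=e_i+1+2s,\label{E:two}
\end{align}
where $\epsilon_i$ is the $i$-th unit vector.

By the theorem of Casselman and Osborne, $M=\U(\n_G)M_0$ for a finite dimensional subspace $M_0$ \cite[Section 3.7]{Wa}. The growth estimate gives an integer $e_0$ such that $Z(e,v)$ is holomorphic on $\re s>-1$ whenever $v\in M_0$ and all $e_i\geq e_0$. By \eqref{E:one}, the same $e_0$ works for all $v\in M$.

We prove the assertion for all $v$ at once, by induction on $\sum_i\max(e_0-e_i,0)$. Choose $i$ with $e_i<e_0$. Let $b$ be the minimal polynomial of $\xi_i$ on $M/\n_{\xi_i}M$, and write $b(x)-b(-y)=(x+y)q(x,y)$. Then \eqref{E:two} gives
\begin{equation}\label{E:functional}
  b(-y_i)\,Z(e,v)=Z\big(e,b(\xi_i)v\big)-\partial_{z_i}Z\big(e+\epsilon_i,q(\xi_i,y_i)v\big).
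\end{equation}
The vector $b(\xi_i)v$ lies in $\n_{\xi_i}M$, and every weight $\beta$ of $\n_{\xi_i}$ satisfies $\underline\beta\geq\epsilon_i$. By \eqref{E:one} and the induction hypothesis, the right side of \eqref{E:functional} is meromorphic on $\re s>-1$ and holomorphic at $0$.

At $s=0$, the number $-y_i=-e_i-1$ is an integer at most $2\rho_H(\xi_i)$, by \eqref{E:range}. It is not a root of $b$, because $M$ is nonresonant. Dividing by $b(-y_i)$ completes the induction.
\end{proof}

Define a regular holonomic module on $\overline X\times\BB$ by
\[
  \NN=(j_*\widetilde\MM^\dagger)^\dagger.
\]
Its restriction to $X\times\BB$ is $\widetilde\MM$. It is the extension usually written $j_!\widetilde\MM$.

\begin{lemma}\label{L:lift}
Assume that $M$ is nonresonant. There is a map of complexes
\[
  R:C^\bullet\rightarrow\Gamma(\overline X\times\BB,\Omega^\bullet_{\overline X}\otimes\NN)
\]
such that $R(c)$ restricts to $\omega_c$ on $X\times\BB$, and
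\begin{equation}\label{E:R}
  S(R(c),m')=\big(\varrho^sS(\omega_c,m')\big)\big|_{s=0}
\end{equation}
for all local sections $m'$ of $j_*\widetilde\MM^\dagger$.
\end{lemma}

\begin{proof}
By (D1), formula \eqref{E:R} defines $R(c)$ once we know that its right side satisfies the rule for differential operators acting on $m'$. This is clear for functions and for operators along $\BB$. Let $\delta$ be a local holomorphic vector field on $\overline X$. In a holomorphic frame of $\Omega^k_{\overline X}$ we have
\[
  \bar\delta\big(\varrho^sS(\omega_c,m')\big)=\varrho^sS(\omega_c,\delta m')+s\,(\bar\delta\log\varrho)\,\varrho^sS(\omega_c,m').
\]
Here $\bar\delta\log\varrho$ is the sum of $\overline{\delta f/f}$ and a smooth function. Since $(\delta f/f)m'$ is again a section of $j_*\widetilde\MM^\dagger$, Proposition \ref{P:regular} shows that the last term vanishes at $s=0$. So $R(c)$ is well defined, and it restricts to $\omega_c$.

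Likewise
\[
  \partial\big(\varrho^sS(\omega_c,m')\big)=\varrho^sS(\nabla\omega_c,m')+s\,\varrho^s\,\partial\log\varrho\wedge S(\omega_c,m').
\]
The form $\partial\log\varrho$ is the sum of $df/f$ and a smooth form. By Proposition \ref{P:regular}, the last term vanishes at $s=0$. Hence $R$ commutes with the differentials.
\end{proof}

\section{A proof of Theorem \ref{T:main}}

\subsection{The nonresonant case}
For $K_H$ fixed vectors $u\in M^c$ and $v\in M$, and for $\re s\gg0$, put
\[
  I_s(u,v)=\int_H\varrho^\flat(h)^s\,c_M(u\otimes v)(h)\,dh.
\]

\begin{proposition}\label{P:nonresonant}
Assume \eqref{E:standing}, and let $M$ be nonresonant. Then $\oH_i(M)=0$ for $i>0$. The function $I_s(u,v)$ continues meromorphically to $\re s>-1$ and is holomorphic at $0$. If $I_0(u,v)=0$ for all $u$, then the class of $v$ in $\oH_0(M)$ is zero.
\end{proposition}

\begin{proof}
Since $\DD_\lambda$-modules have no higher cohomology,
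\[
  E^k:=\mathbb H^k(\overline X\times\BB,\Omega_{\overline X}^\bullet\otimes\NN)=\Gamma(\BB,\HH^{k-d}p_+\NN).
\]
Lemma \ref{L:lift} and restriction to $X\times\BB$ give maps
\[
  \oH^k(C^\bullet)\xrightarrow{\ R\ }E^k\longrightarrow\oH^k(\mathcal A^\bullet).
\]
Their composition is the inclusion of a direct summand. So the first map is injective.

By (D2), $\HH^{k-d}p_+\NN$ is the Hermitian dual of $\HH^{d-k}p_+(j_*\widetilde\MM^\dagger)$. As $X$ is affine, the latter is the cohomology in degree $2d-k$ of the direct image of the complex $\Omega_X^\bullet\otimes\widetilde\MM^\dagger$. This complex lies in degrees $0,\dots,d$. Hence $E^k=0$ for $k<d$, and $\oH_i(M)=\oH^{d-i}(C^\bullet)=0$ for $i>0$.

For $k=d$, Lemma \ref{L:pairing} and (D2) pair $E^d$ nondegenerately with the space $\Gamma(\BB,\HH^0p_+j_*\widetilde\MM^\dagger)$. This space consists of the classes of forms
\[
  \eta'\in\Gamma(X\times\BB,\Omega_X^d\otimes\widetilde\MM^\dagger).
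\]
By \eqref{E:R}, the pairing of $R(v)$ with $\eta'$ is, up to a nonzero constant, the value at $s=0$ of the continuation of
\[
  \int_X\varrho^s\,\la\omega_v,\eta'\ra.
\]
The function $\varrho$, the form $\omega_v$ and the pairing along $\BB$ are all $U_H$ invariant. So the integral is unchanged when $\eta'$ is replaced by its average over $U_H$. That average is $H_\C$ invariant, and hence equals $\omega_{v'}$ for some $K_H$ fixed $v'\in M^\dagger$. By Lemma \ref{L:integral}, the integral is $C\,I_s(v',v)$.

Taking $\eta'=\omega_{v'}$ gives the continuation of $I_s$. If $I_0(\cdot\,,v)=0$, then $R(v)$ is zero in $E^d$. By injectivity, $v$ is zero in $\oH^d(C^\bullet)=\oH_0(M)$.
\end{proof}

\subsection{The proof}
We return to the hypotheses of Theorem \ref{T:main}. The $\oL^1$ property passes to $M^c$ and to subquotients of $M$. By symmetry, it suffices to prove (1) together with
\begin{equation}\label{E:injective}
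  v\in\oH_0(M),\quad I(\cdot\,,v)=0\quad\Longrightarrow\quad v=0.
\end{equation}

Let $H^0$ be the identity component of $H$. The homology for $H$ is the space of invariants of the finite group $H/H^0$ in the homology for $H^0$. The pairing for $H^0$ is invariant under this group, and on the invariants it is a nonzero multiple of the pairing for $H$. So we may assume that $H$ is connected. We may then replace $G$, $G_\C$ and $H_\C$ by their identity components.

Let $0\rightarrow M'\rightarrow M\rightarrow M''\rightarrow0$ be exact, and suppose that the theorem holds for $M'$ and $M''$. Then (1) holds for $M$, and the sequence of coinvariants is exact. Let $v$ be as in \eqref{E:injective}. Pairing with $(M'')^c\subset M^c$ shows that $v$ maps to zero in $\oH_0(M'')$. So $v$ comes from $\oH_0(M')$. As $M^c$ maps onto $(M')^c$, it follows that $v=0$. We may therefore assume that $M$ is irreducible.

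The kernel of $H\rightarrow H_\C$ is now a finite central subgroup of $G$, contained in $K_H$. It acts on $M$ by a character. If this character is nontrivial, then all $\oH_i(M)$ vanish. Otherwise \eqref{E:standing} holds.

By Lemma \ref{L:exponents}, $M$ is nonresonant, and Proposition \ref{P:nonresonant} gives (1). Since $0<\varrho^\flat\leq1$, the integral $I_s(u,v)$ converges for $\re s\geq0$. It is holomorphic for $\re s>0$ and tends to $I(u,v)$ as $s$ decreases to $0$. Hence $I_0=I$. Every class in $\oH_0(M)$ has a $K_H$ fixed representative, so the same proposition gives \eqref{E:injective}. \qed

\section{Branching rules}\label{S:branching}

\subsection{Homomorphisms and extensions}
Let $M_1$ be a Harish-Chandra module of $H$. Regard $H$ as the diagonal subgroup of $G\times H$, and assume that $M\otimes M_1^c$ is $\oL^1$ on it. For $u\in M^c$ and $w\in M_1$, define $T_{u,w}\in\Hom_{\h,K_H}(M,M_1)$ by
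\[
  u_1(T_{u,w}v)=\int_Hc_M(u\otimes v)(h)\,c_{M_1}(u_1\otimes w)(h^{-1})\,dh,\qquad v\in M,\ u_1\in M_1^c.
\]

\begin{theorem}\label{T:branching}
Under this assumption, $\Ext^i_{\h,K_H}(M,M_1)=0$ for all $i>0$. On any finite dimensional subspace of $M$, each element of $\Hom_{\h,K_H}(M,M_1)$ agrees with a linear combination of the $T_{u,w}$. If the span of the $T_{u,w}$ is finite dimensional, it is all of $\Hom_{\h,K_H}(M,M_1)$.
\end{theorem}

\begin{proof}
The group $\Ext^i_{\h,K_H}(M,M_1)$ is the dual of $\oH_i(M\otimes M_1^c)$ \cite[Chapter III]{KV}. This gives the first assertion. By Theorem \ref{T:main}, the $T_{u,w}$ separate the points of $\oH_0(M\otimes M_1^c)$. So they span the dual of each of its finite dimensional subspaces. Since $M_1$ is admissible, the other assertions follow.
\end{proof}

\subsection{The discrete spectrum of a restriction}
Let $\pi$ be an irreducible unitary representation of $G$, and let $\sigma$ be an irreducible square integrable representation of $H$. Let $M$ and $M_1$ be their Harish-Chandra modules.

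\begin{theorem}\label{T:discrete}
Assume that $\pi$ is tempered, or that $\sigma$ is integrable. Then $\oH_0(M\otimes M_1^c)$ is canonically a dense subspace of the multiplicity space of $\sigma$ in the Hilbert space $\pi|_H$. In particular,
\[
  \dim\Hom_H(\sigma,\pi|_H)=\dim\Hom_{\h,K_H}(M,M_1)\quad\textrm{in }\{0,1,2,\dots,\infty\}.
\]
Moreover $\Ext^i_{\h,K_H}(M,M_1)=0$ for all $i>0$.
\end{theorem}

\begin{proof}
If $\pi$ is tempered, so is $\pi|_H$. Its $K$ finite coefficients are then bounded by multiples of Harish-Chandra's function $\Xi_H$ \cite{CHH}, while those of $\sigma$ lie in the Schwartz space of $H$. If $\sigma$ is integrable, we use that the coefficients of $\pi$ are bounded. In both cases $M\otimes M_1^c$ is $\oL^1$ on $H$.

Write the $\sigma$ isotypic part of $\pi|_H$ as $\sigma\widehat\otimes\mathcal E$. Let $\kappa:M\otimes\overline{M_1}\rightarrow\mathcal E$ be the projection onto this part, followed by contraction. Its image is dense. Let $d_\sigma$ be the formal degree. The function $h\mapsto\overline{(\sigma(h)w,w')}$ lies in the reduced $C^*$-algebra of $H$ in the first case, and in $\oL^1(H)$ in the second. It acts on $\sigma$ as $d_\sigma^{-1}(\cdot\,,w)w'$. It acts by zero on every other irreducible tempered, respectively unitary, representation. Therefore
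\[
  \int_H(\pi(h)v,v')\,\overline{(\sigma(h)w,w')}\,dh=d_\sigma^{-1}\big(\kappa(v\otimes\bar w),\kappa(v'\otimes\bar w')\big).
\]
So the kernel of $\kappa$ is the kernel of $I$. By Theorem \ref{T:main}, $\kappa$ induces an injection of $\oH_0(M\otimes M_1^c)$ into $\mathcal E$. The last assertion is part of Theorem \ref{T:branching}.
\end{proof}

The pair $(G,H)$ is arbitrary here, and $\pi|_H$ may have continuous spectrum.

\subsection{Gan--Gross--Prasad pairs}

\begin{proposition}
Let $(G,H)$ be $(\operatorname{U}(p+1,q),\operatorname{U}(p,q))$ or $(\operatorname{SO}(p+1,q),\operatorname{SO}(p,q))$. Let $M$ and $M_1$ be irreducible and tempered. Then $\Ext^i_{\h,K_H}(M,M_1)=0$ for $i>0$. The space $\Hom_{\h,K_H}(M,M_1)$ has dimension at most one and is spanned by the $T_{u,w}$.
\end{proposition}

\begin{proof}
The function $\Xi_G\Xi_H$ is integrable on $H$ \cite{II,Ha}. So Theorem \ref{T:branching} applies. By the estimate of \cite{Su2}, the $T_{u,w}$ extend continuously to smooth vectors. They span a space of dimension at most one by \cite{SZ}.
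\end{proof}

\subsection{Theta correspondence}
Let $(G_1,G_2)$ be a reductive dual pair in a real symplectic group. We use the same letters for the inverse images in the metaplectic group $\operatorname{Mp}$, and write $K_1,K_2$ for compatible maximal compact subgroups. Let $\mathcal Y$ be the Harish-Chandra module of the oscillator representation, and let $\pi$ be an irreducible genuine $(\g_1,K_1)$ module. The full theta lift is the $(\g_2,K_2)$ module
\[
  \Theta(\pi)=\oH_0(\g_1,K_1;\mathcal Y\otimes\pi^c).
\]

\begin{theorem}\label{T:theta}
Assume that $\mathcal Y\otimes\pi^c$ is $\oL^1$ on $G_1$. Then
\begin{enumerate}
  \item $\Ext^i_{\g_1,K_1}(\mathcal Y,\pi)=0$ for all $i>0$;
  \item the integrals over $G_1$ of the coefficients of $\mathcal Y\otimes\pi^c$ are not all zero if and only if $\pi$ is a quotient of $\mathcal Y$;
  \item $\Theta(\pi)$ is zero or irreducible.
\end{enumerate}
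\end{theorem}

\begin{proof}
The first two assertions follow from Theorem \ref{T:branching} for $G_1\subset\operatorname{Mp}$. Put $\Theta'=\oH_0(\g_1,K_1;\mathcal Y^c\otimes\pi)$. This is the full lift of $\pi^c$ for the opposite oscillator representation. By Theorem \ref{T:main}, $I$ pairs $\Theta'$ and $\Theta(\pi)$ nondegenerately. The pairing is $(\g_2,K_2)$ invariant, because $G_2$ commutes with $G_1$.

Assume that $\Theta(\pi)\neq0$. Let $\alpha_1$ be a $K_1$ type of minimal degree in $\pi$, and let $\alpha_2$ correspond to it in the joint harmonics. In proving the duality theorem, Howe shows that the $\alpha_2$ isotypic component generates $\Theta(\pi)$, and that its multiplicity space is irreducible under $\U(\g_2)^{K_2}$ \cite[Section 4]{Ho}. So a proper submodule $V\subset\Theta(\pi)$ does not contain $\alpha_2$.

For the opposite oscillator representation, $\alpha_1^c$ has minimal degree in $\pi^c$ and corresponds to $\alpha_2^c$. Hence $\Theta'$ is generated by its $\alpha_2^c$ isotypic component. The submodule $V$ is orthogonal to this component, and therefore to all of $\Theta'$. Thus $V=0$.
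\end{proof}

By Li's estimates for the coefficients of $\mathcal Y$ \cite{Li1}, the hypothesis holds for every tempered $\pi$ in the following cases:
\begin{enumerate}
  \item $(G_1,G_2)=(\operatorname{Sp}_{2n}(\R),\operatorname{O}(p,q))$ with $p+q\geq2n+1$;
  \item $(G_1,G_2)=(\operatorname{O}(p,q),\operatorname{Sp}_{2n}(\R))$ with $2n\geq p+q-1$;
  \item $(G_1,G_2)=(\operatorname{U}(p,q),\operatorname{U}(r,s))$ with $r+s\geq p+q$.
\end{enumerate}
There is no condition on the signature or the real rank of $G_2$.

\subsection{A multiplicity formula}
Choose a good $K$ stable filtration of $M$, indexed by nonnegative integers. Put
\[
  P(q)=\sum_{i,j\geq0}(-1)^iq^{i+j}\dim\big(\wedge^i\p_H\otimes\gr_jM\big)^{K_H}.
\]
Let $\mathcal V\subset\p^*$ be the intersection of the associated variety of $M$ with the annihilator of $\p_H$.

\begin{proposition}
Assume that $M$ is $\oL^1$ on $H$, and that every $K_H$ invariant polynomial on $\p^*$ without constant term vanishes on $\mathcal V$. Then $P$ is a polynomial, and
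\[
  \dim\Hom_{\h,K_H}(M,\C)=P(1).
\]
\end{proposition}

\begin{proof}
Filter the complex $(\wedge^\bullet\p_H\otimes M)^{K_H}$ by total degree. The associated graded complex is the invariant part of the Koszul complex of $\gr M$ for $\p_H$. The Koszul homology is a finitely generated $\operatorname{S}(\p)$ module supported on $\mathcal V$. Its invariants are finitely generated over $\operatorname{S}(\p)^{K_H}$, and are killed by a power of the augmentation ideal. So they are finite dimensional, and their graded Euler characteristic is $P$. The spectral sequence gives $P(1)=\sum_i(-1)^i\dim\oH_i(M)$. Now apply Theorem \ref{T:main}.
\end{proof}

Applied to $M\otimes M_1^c$, this computes the multiplicities of Theorem \ref{T:discrete} from graded $K$ types, whenever the condition on $\mathcal V$ holds.

\subsection{$\operatorname{SL}_2(\R)$}\label{S:sl2}
Take $G=H=\operatorname{SL}_2(\R)$, and let $M$ be the holomorphic discrete series of lowest weight $2$. Its coefficients lie in $\oL^{1+\epsilon}(H)$ for every $\epsilon>0$, but $\oH_1(M)=\C$. Its exponent along the positive coroot $\xi$ is $2=2\rho_H(\xi)$. So both the integrability hypothesis and the endpoint in the definition of nonresonance are sharp.

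\subsection{Final remarks}
Proposition \ref{P:nonresonant} does not require convergence. For a nonresonant module with divergent integrals, the higher homology still vanishes, and the regularized integrals $I_0$ separate the coinvariants.

All homology and Ext groups in this paper are those of $(\h,K_H)$ modules. We have not compared them with the Schwartz homology of the smooth globalization. Nor do we treat nonreductive subgroups with characters, which occur in Bessel and Fourier--Jacobi models of higher corank.

\end{document}
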